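\documentclass[11pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
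\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Infinite families of non-CM Hilbert modular forms\\ of partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that each of the fields $\QQ(\sqrt2)$, $\QQ(\sqrt5)$ and $\QQ(\zeta_7)^+$ carries infinitely many Hilbert newforms of partial weight one which have no complex multiplication and are pairwise inequivalent under twisting. The weights are $(2,1)$ and $(2,1,1)$. The forms are obtained by specialising a Galois representation over a Shimura curve of genus zero.

MSC Classification: 11F41 (Hilbert modular forms), 11F80 (Galois representations), 11G18 (Shimura varieties), 12E25 (Hilbert's irreducibility theorem).
\end{abstract}

\section{Introduction}

A Hilbert modular form has \emph{partial weight one} if some, but not all, of its weights equal $1$. Such forms do not occur in Betti cohomology, no dimension formula is known for them, and they do not correspond to Artin representations. The only classical source is induction from Hecke characters of CM fields. We are interested in the remaining forms, counted as follows.

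\medskip
\noindent\textbf{Definition A.} \emph{A \emph{newform} of weight $k=(k_1,\dots,k_d)$ over a totally real field $F$ of degree $d$ is a unitary cuspidal automorphic representation $\Pi$ of $\GL_2(\mathbb A_F)$ generated by a holomorphic form of weight $k$. It is \emph{non-CM} if $\Pi\not\cong\Pi\otimes\chi$ for every non-trivial Hecke character $\chi$. Two newforms $\Pi,\Pi'$ are \emph{twist-equivalent} if $\Pi'\cong\Pi\otimes\chi$ for some $\chi$.}
\medskip

Whether non-CM newforms of partial weight one exist at all was a folklore question going back to the 1980s. Moy and Specter \cite{MS} answered it by a computer search, which produced a conjugate pair of weight $(5,1)$ over $\QQ(\sqrt5)$. More recently, Mudigonda \cite{Mud} has computed spaces of weight $(1,2)$ over $\QQ(\sqrt2)$ and $\QQ(\sqrt5)$ in a range of levels. As far as we know, no totally real field has been shown to carry infinitely many twist classes of such forms. We show that this happens for the two real quadratic fields and the totally real cubic field of smallest discriminant.

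\medskip
\noindent\textbf{Theorem B.} \emph{There are infinitely many pairwise twist-inequivalent non-CM newforms}

\emph{{\rm(1)} of weight $(2,1)$ over $\QQ(\sqrt2)$,}

\emph{{\rm(2)} of weight $(2,1)$ over $\QQ(\sqrt5)$,}

\emph{{\rm(3)} of weight $(2,1,1)$ over $\QQ(\zeta_7)^+$.}

\noindent\emph{Every totally real finite solvable Galois extension of one of these fields also carries infinitely many twist classes of non-CM newforms of partial weight one.}
\medskip

Theorem \ref{thm:main} and Corollaries \ref{cor:three} and \ref{cor:bc} are more precise. In each of the three cases, the forms correspond to specialisations of a single representation $G_{F(T)}\to\PGL_2(\ZZ_p)$, where $p=7$, $11$, $13$ respectively.

The weights above have mixed parity, and the Galois representations attached to such forms are naturally projective (see \cite{Pat,DLP}). The expectation that points of Shimura curves, or Mumford's abelian fourfolds, correspond to forms of weight $(2,1,\dots,1)$ is not new; compare \cite{Pat} and \cite{Cal}. Our task is to prove it for infinitely many points without enlarging the ground field.

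The results we quote are collected in \S\ref{sec:basics}. In \S\ref{sec:criterion}, we prove the modularity criterion that we need. As in the work of Buzzard--Taylor \cite{BT} and Kassaei \cite{Kas} in parallel weight one, we combine the $p$-adic forms given by the different orderings of the Frobenius eigenvalues. We show that the result is classical by comparing pole orders modulo $p$. This argument is close to Schaeffer's Hecke stability method (see \cite[\S1.1]{MS}) and to the doubling arguments of \cite{CG,BCGP}, and, as in \cite{BCGP}, we work away from a locus of codimension two.

In \S\ref{sec:families}, we construct the families. Specialisation with prescribed local behaviour, followed by a modularity theorem, is the technique used in \cite[\S5]{ALW} to obtain infinitely many non-liftable mod $p$ forms of weight one. Here it is applied to a $p$-adic tower over a triangle Shimura curve. The main point is that, in three cases, the covering on which the mod $p$ representation becomes dihedral still has genus zero for a totally split prime $p$, and has $p$-adic points with the right local behaviour near an elliptic point.

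\section{Basics}\label{sec:basics}

Throughout, $F$ is a totally real field of degree $d\ge2$ and narrow class number one, with ring of integers $O_F$ and different $\fd$, and $p\ge7$ is a prime number which is totally split in $F$. Let $\tau_1,\dots,\tau_d:F\to\QQ_p$ be the embeddings and $\fp_i=(\pi_i)$ the corresponding primes, with $\pi_i$ totally positive. We fix an isomorphism $\iota:\overline{\QQ}_p\cong\CC$, by which the $\tau_i$ also index the real places. For $a\in F\otimes\QQ_p$ and $k\in\ZZ^d$, put $a^k=\prod_i\tau_i(a)^{k_i}$. An integer used as an exponent in this way denotes a constant vector.

We let $\cO$ be the ring of integers of a finite extension of $\QQ_p$, enlarged when necessary, and $\varpi$ a uniformiser.

\subsection{Galois representations and Hilbert modular forms}

Galois representations are continuous, $\Frob_v$ is an arithmetic Frobenius, and $\epsilon$ is the $p$-adic cyclotomic character. We view characters of $G_{F_v}$ as characters of $F_v^\times$, with uniformisers corresponding to $\Frob_v$. Thus, on $\QQ_p^\times$, we have $\epsilon(p)=1$ and $\epsilon(u)=u^{-1}$ for $u\in\ZZ_p^\times$.

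A representation $r:G_F\to\PGL_2(\cO)$ is \emph{modular of weight $k$} if there is a newform of weight $k$ whose Satake parameter at $v$ maps to the class of $\iota r(\Frob_v)^{\rm ss}$ in $\PGL_2(\CC)$ for almost all $v$. A mod $p$ representation is \emph{modular} if it comes from a regular algebraic newform.

Let $\rho:G_F\to\GL_2(\cO)$ have determinant of finite order, and let $m_1,\dots,m_d\ge3$ be odd. We call $\rho$ \emph{ordinary of weight $m$} if, for every $i$,
\begin{equation}\label{eq:tri}
\rho|_{G_{F_{\fp_i}}}\cong\begin{pmatrix}\chi_{1,i}&*\\0&\chi_{2,i}\end{pmatrix}
\end{equation}
with $\chi_{2,i}(u)=u^{(m_i-1)/2}$ on an open subgroup of $\ZZ_p^\times$.

\begin{thm}\label{thm:lift}
Let $\rhobar:G_F\to\GL_2(\overline{\FF}_p)$ be modular, irreducible on $G_{F(\zeta_p)}$, and reducible at each prime above $p$.

\noindent{\rm(1)} It comes from an $\iota$-ordinary regular algebraic newform.

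\noindent{\rm(2)} Every finitely ramified lift of $\rhobar$ which has determinant of finite order and is ordinary of weight $m$ is attached to a newform of weight $m$.
\end{thm}

Part (1) is \cite[Theorem A]{BGG}. Given (1), part (2) is a case of the ordinary lifting theorem of Geraghty and Thorne, in the form \cite[Theorem 2.4.1]{BGGT}. In (2), we normalise the newform so that its Satake parameters are the eigenvalues of the $\rho(\Frob_v)$. Local-global compatibility holds at all finite places (see \cite{Ski} and the references there).

We also need the following finiteness theorem of Thorne \cite[Theorem 2.4.2]{BGGT}.

\begin{thm}\label{thm:fin}
Let $M$ be an imaginary CM field with $\zeta_p\notin M$. Let $\Sigma$ be a finite set of primes of $M^+$, all split in $M$, containing those above $p$. Let $\rhobar:G_M\to\GL_2(\cO/\varpi)$ be absolutely irreducible on $G_{M(\zeta_p)}$ and come from an $\iota$-ordinary regular algebraic polarised cuspidal representation unramified outside $\Sigma$. Fix an algebraic lift of the multiplier and a regular weight compatible with it. Then the universal ring for polarised deformations with this multiplier, unramified outside $\Sigma$ and semistable ordinary of this weight above $p$, is finite over $\cO$.
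\end{thm}

\subsection{Hilbert modular varieties and $p$-adic forms}\label{ssec:hmv}

Our references are \cite{Rap}, \cite[Chapter I]{Kat} and \cite[Chapter 4]{Hid}. Let $N\ge4$ be prime to $p$. Let $\Gamma_0(N)$ be the group of $\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)\in\SL_2(F)$ with $a,a'\in O_F$, $b\in\fd^{-1}$ and $c\in N\fd$. A form on $\Gamma_0(N)$ has character $\psi$ if such a matrix acts on it by $\psi(a')$. Cusp forms have expansions $\sum a(\nu)q^\nu$, indexed by the totally positive $\nu\in O_F$.

Let $X/\cO$ be the smooth scheme classifying principally polarised abelian schemes $A$ of dimension $d$ with real multiplication by $O_F$ and an embedding $\mu_N\otimes\fd^{-1}\hookrightarrow A$. Its Hodge bundle is a sum of line bundles $\omega_i$. Put $\omega^k=\bigotimes\omega_i^{k_i}$ and $X_n=X\otimes\cO/\varpi^n$.

Each $A[\fp_i^\infty]$ has height $2$ and dimension $1$. Its Hasse invariant vanishes to order one along a smooth divisor $D_i\subset X_1$, and these divisors cross normally. Let $X_n^{\ord}\subset X_n$ be the complement of their union.

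Katz's ring $\cV$ of $p$-adic modular forms is the ring of functions on the Igusa tower over the ordinary locus. It has an action of $(O_F\otimes\ZZ_p)^\times\times(O_F/N)^\times$ and the following properties.

\smallskip
(V1) It is $\varpi$-adically complete and flat, and $q$-expansion is injective on every $\cV/\varpi^n$.

(V2) A form of weight $m$ on $\Gamma_0(pN)$, with character $\psi_p\psi$ and coefficients in $\cO$, lies in $\cV$, and $(u,a)$ acts on it by $u^m\psi_p(u)\psi(a)$.

(V3) The submodule $\cV_k(\psi)$ on which $(u,a)$ acts by $u^k\psi(a)$ is the $\psi$-eigenspace of $\varprojlim H^0(X_n^{\ord},\omega^k)$.
\smallskip

For a totally positive prime element $\pi\nmid N$, the Hecke operator $T(\pi)$ in weight $k$ and character $\psi$ acts on coefficients by
\begin{equation}\label{eq:hecke}
a(\nu)\longmapsto a(\pi\nu)+c(\pi)a(\nu/\pi),\qquad c(\pi)=\psi(\pi)\pi^{k-1}.
\end{equation}

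We recall the geometry of $T(\pi_i)$ (see \cite{Pap}; by Serre--Tate theory, the local picture is that of $X_0(p)$ times a smooth factor). Let $Y$ classify points of $X$ together with a subgroup $H\subset A[\fp_i]$ of order $p$, and let $\phi:A\to A/H$ be the quotient map. We give $A/H$ the induced level structure and the polarisation which pulls back to $\pi_i$ times that of $A$. The maps $p_1,p_2:Y\to X$ given by $A$ and $A/H$ are finite and flat, and $p_1^{-1}(D_j)=p_2^{-1}(D_j)$ as sets for all $j$.

The special fibre of $Y$ is the union of two smooth subschemes $Y^m$ and $Y^e$, on which $H$ is generically multiplicative and \'etale respectively. They cross along a divisor $Z$, which both projections identify with $D_i$. The maps $p_1|_{Y^m}$ and $p_2|_{Y^e}$ are isomorphisms onto $X_1$. The maps $p_2|_{Y^m}$ and $p_1|_{Y^e}$ are purely inseparable of degree $p$. In suitable formal coordinates at a point of $Z=\{x_i=0\}$, they raise $x_i$ to the $p$-th power and fix the other coordinates.

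Suppose $k_i\ge1$, and consider
$$\tr_{p_1}\circ\,\phi^*:\ p_{1*}p_2^*\omega^k\longrightarrow\omega^k.$$
This map is divisible by $p$, as can be checked over the ordinary locus: on the multiplicative part $\phi^*$ is divisible by $p^{k_i}$, and on the \'etale part the trace is divisible by $p$. Let $T_i$ be its quotient by $p$. Evaluation on the Tate object shows that $T_i$ acts on $\cV_k(\psi)$ by \eqref{eq:hecke}. It also shows that $p^{-k_i}\phi^*p_2^*$, taken on the multiplicative part, is a unit multiple of
$$W_i:\ \sum a(\nu)q^\nu\longmapsto\sum a(\nu)q^{\pi_i\nu}.$$
In particular, $W_i$ preserves $\cV_k(\psi)$.

\subsection{Shimura curves}\label{ssec:shim}

Let $B/F$ be a quaternion algebra which is split at exactly one real place and at all primes above $p$. Let $K\subset\widehat B^\times$ be the normaliser of a maximal order $\widehat O_B$. An open subgroup $K'\subset K$ defines a smooth projective Shimura curve $S_{K'}$ over $F$, with complex points $B^\times\backslash(\CC\smallsetminus\RR)\times\widehat B^\times/K'$. As $F$ has narrow class number one, $S=S_K$ is geometrically connected. Let $S^\circ$ be the complement of its elliptic points.

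Put $\fp=\fp_1$. Projection to the $\fp$-component gives a surjection $K\to\PGL_2(\ZZ_p)$. The kernels of its reductions define $\PGL_2(\ZZ/p^n)$-coverings $S_n\to S$, \'etale over $S^\circ$, and hence a representation
$$r:\pi_1(S^\circ)\longrightarrow\PGL_2(\ZZ_p).$$
By strong approximation, the image of the geometric fundamental group contains $\PSL_2(\ZZ_p)$. The image of inertia at an elliptic point of order $e$ is cyclic of order $e$. For a point $x$ of $S^\circ$, or of a covering of it, we write $r_x$ for the specialisation of $r$ at $x$ and $\bar r_x$ for its reduction modulo $p$.

We use the following results of Carayol \cite[\S\S0, 1.4, 5, 6]{Car}.

\begin{thm}\label{thm:car}
Let $v\mid p$, and let $H$ run through the sufficiently small compact open subgroups of the prime-to-$v$ part of $\widehat B^\times$.

\noindent{\rm(1)} The curves $C_H=S_{\GL_2(O_{F_v})\times H}$ have smooth proper models over $O_{F_v}$, with finite \'etale transition maps. The action of the prime-to-$v$ part of $\widehat B^\times$ extends to this system.

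\noindent{\rm(2)} The limit of these models carries a $p$-divisible group of height $2$ and dimension $1$, whose Tate module is the local system defined by the tower of levels at $v$.
\end{thm}

\section{A modularity criterion}\label{sec:criterion}

This section is devoted to the following statement.

\begin{prop}\label{prop:crit}
Let $k\in\{1,2\}^d$ be non-constant. Let $\rho:G_F\to\GL_2(\cO)$ be finitely ramified and totally odd, with determinant $\delta$ of finite order prime to $p$. Suppose that

{\rm(a)} $\rhobar$ is modular and absolutely irreducible on $G_{F(\zeta_p)}$,

{\rm(b)} for every $i$, we have \eqref{eq:tri} with $\chi_{1,i}/\chi_{2,i}=\epsilon^{k_i-1}\eta_i$, where $\eta_i$ is unramified and $\eta_i\not\equiv1\bmod\varpi$,

{\rm(c)} the extension \eqref{eq:tri} is split whenever $k_i=1$.

\noindent Then the projectivisation of $\rho$ is modular of weight $k$.
\end{prop}

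Choose an even integer $N_0$ prime to $p$, divisible by the discriminant of $F$, such that $\rho$ is unramified outside $N_0p$. At primes dividing $N_0$, every lift of $\rhobar$ has the same Swan conductor as $\rhobar$. We may therefore fix a power $N$ of $N_0$ whose exponent at each $v\mid N_0$ exceeds the conductor exponent of every lift by at least $2$. Define a character of $(O_F/N)^\times$ by $\psi(a)=\prod_{v\mid N}\delta_v(a)^{-1}$.

\subsection{Galois representations and $p$-adic forms}

When $k_i=1$, the two characters in \eqref{eq:tri} can be taken in either order. A \emph{refinement} is a choice of order for each such $i$. Given a refinement, put $f(\rho)=\sum a(\rho,\nu)q^\nu$, where $\nu$ runs through the totally positive integers prime to $N$ and
\begin{equation}\label{eq:coef}
a(\rho,\nu)=\prod_{v\nmid Np}\tr\Sym^{v(\nu)}\rho(\Frob_v)\cdot\prod_{i=1}^d\chi_{2,i}(\tau_i(\nu)).
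\end{equation}

\begin{lem}\label{lem:padic}
For every refinement, $f(\rho)\in\cV_k(\psi)$.
\end{lem}

\begin{proof}
Let $R$ be the universal ring for deformations of $\rhobar$ with determinant $\delta$ which are unramified outside $Np$ and have the shape \eqref{eq:tri}, with quotient characters lifting the $\overline\chi_{2,i}$. It exists because $\overline\chi_{1,i}\ne\overline\chi_{2,i}$. The restrictions of the quotient characters to $1+p\ZZ_p$ make $R$ an algebra over $\Lambda=\cO[[(1+p\ZZ_p)^d]]$. For $m\in\ZZ^d$, let $\kappa_m:\Lambda\to\cO$ be given by $u\mapsto u^{(m-1)/2}$. Then $\rho$ defines a point $x_0:R\to\cO$ above $\kappa_k$. We approximate it by points of regular weight.

\smallskip\noindent\emph{Step 1: every irreducible component of $R$ has dimension at least $d+1$.}
By (b), we have $\overline\chi_{1,i}/\overline\chi_{2,i}\ne\overline\epsilon$. Local duality gives $H^2(G_{F_{\fp_i}},\mathfrak b)=0$, where $\mathfrak b\subset\mathrm{ad}^0\rhobar$ consists of the upper triangular matrices. So the local condition at $\fp_i$ is formally smooth, and it remains so when $\chi_{2,i}|_{1+p\ZZ_p}$ is fixed. Its tangent space has dimension $h^0(G_{F_{\fp_i}},\mathrm{ad}^0\rhobar)+2$.

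In the usual presentation of $R$ over $\cO$ (see \cite{Boe}), the number of generators minus the number of relations is bounded below by a sum of local terms. These are $2$ at each $\fp_i$, $0$ at each $v\mid N$, and $-1$ at each real place. The sum is $d$, as required.

\smallskip\noindent\emph{Step 2: $R$ is finite over $\Lambda$.}
We follow \cite[\S7]{GG}. It suffices to show that $R_3=R\otimes_{\Lambda,\kappa_3}\cO$ is finite over $\cO$. Take a newform as in Theorem \ref{thm:lift}(1). Choose an imaginary CM field $M$, solvable and Galois over $F$ and linearly disjoint from $\overline F{}^{\ker\rhobar}(\zeta_p)$, such that its completions above $p$ contain $\zeta_p$ and all primes of $M^+$ dividing $Np$ or the level of this newform split in $M$. By base change, Theorem \ref{thm:fin} applies to $\rhobar|_{G_M}$, with multiplier $\delta$ and Hodge--Tate weights $\pm1$. Call the resulting ring $R_M$.

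The universal representation over $R_3$ is symplectic with totally odd multiplier $\delta$, so its restriction to $G_M$ is polarised. The local lifting rings of weight $\kappa_3$ are flat and reduced by Step 1. Their points in characteristic zero become semistable ordinary over $M$, since tamely ramified characters of $G_{\QQ_p}$ become unramified over $\QQ_p(\zeta_p)$. We thus obtain a map $R_M\to R_3$.

Modulo the maximal ideal of $R_M$, the universal representation of $G_F$ has finite image. As $R_3$ is topologically generated by traces, every integral quotient of $R_3/\mathfrak m_{R_M}R_3$ is generated by finitely many sums of roots of unity, and so is finite. Hence $R_3$ is finite over $R_M$, and therefore over $\cO$.

\smallskip\noindent\emph{Step 3: approximation.}
Let $R'$ be the quotient of $R$ by a minimal prime contained in $\ker x_0$. By Steps 1 and 2, it is a domain which is a finite extension of $\Lambda$. Choose weights $m^{(j)}$, with odd entries at least $3$, tending $p$-adically to $k$. This is possible as $p$ is odd.

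Choose $\theta\in R'$ vanishing at $x_0$ and at no other $\overline\QQ_p$-point above $\kappa_k$. Since $\Lambda$ is normal, $\Lambda[\theta]\cong\Lambda[z]/(P)$ for a monic polynomial $P$. The polynomial $\kappa_k(P)$ vanishes at $0$, so the $\kappa_{m^{(j)}}(P)$ have roots tending to $0$. By lying over, there are points $x_j$ of $R'$ above $\kappa_{m^{(j)}}$ with $x_j(\theta)\to0$.

These points have bounded degree, so we may enlarge $\cO$ to contain all their values. By compactness, a subsequence converges uniformly on $R'$. Its limit lies above $\kappa_k$ and kills $\theta$, hence equals $x_0$. Write $\rho_j$ for the corresponding representations. Formula \eqref{eq:coef} makes sense over $R$, so $f(\rho_j)\to f(\rho)$ uniformly in the coefficients.

\smallskip\noindent\emph{Step 4: the series $f(\rho_j)$ are classical.}
Fix $j$, put $m=m^{(j)}$, and let $\chi'_{1,i},\chi'_{2,i}$ be the characters of $\rho_j$. By Theorem \ref{thm:lift}(2), $\rho_j$ is attached to a newform $\Pi$ of weight $m$. The characters
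$$\mu_{1,i}(y)=\chi'_{1,i}(y)\,y^{(m_i-1)/2},\qquad \mu_{2,i}(y)=\chi'_{2,i}(y)\,y^{-(m_i-1)/2}$$
are trivial on $1+p\ZZ_p$, and $(\mu_{1,i}/\mu_{2,i})(p)$ has valuation $m_i-1\ge2$. By local-global compatibility, $\Pi_{\fp_i}$ is the irreducible principal series attached to $(\mu_{1,i},\mu_{2,i})$.

In the Kirillov models, take the spherical vector at $v\nmid Np$, the characteristic function of $O_{F_v}^\times$ at $v\mid N$, and the function $|y|^{1/2}\mu_{2,i}(y)\mathbf 1_{\ZZ_p}(y)$ at $\fp_i$. The second is obtained from the new vector by removing its Euler factor, which raises the exponent of the level by at most $2$. The third is the twist by $\mu_{2,i}$ of a vector of level $p$ in $\Pi_{\fp_i}\otimes\mu_{2,i}^{-1}$.

We get a form of weight $m$ on $\Gamma_0(pN)$ with character $\psi\prod_i(\mu_{2,i}/\mu_{1,i})$. Its $\nu$-th coefficient is $\nu^{m/2}$ times the product of the local functions at $\nu$. By the product formula, this is $a(\rho_j,\nu)$.

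By (V2), $f(\rho_j)$ lies in $\cV$, and $(u,a)$ acts on it by $\psi(a)\prod_iu_i(\chi'_{2,i}/\chi'_{1,i})(u_i)$. By (b), these characters converge to $\psi(a)u^k$. The lemma now follows from (V1).
\end{proof}

\subsection{Hecke operators and poles}

\begin{lem}\label{lem:class}
Let $k\in\{1,2\}^d$, and let $g\in\cV_k(\psi)$ satisfy $T_ig=\lambda_ig$ with $\lambda_i\in\cO$ for all $i$. Whenever $k_i=2$, suppose that $\lambda_i$ is a unit and $\lambda_i^2\not\equiv c(\pi_i)/p\bmod\varpi$. Then $g$ is a classical form of weight $k$ on $\Gamma_0(N)$.
\end{lem}

\begin{proof}
Fix $i$ and put $X'_n=X_n\smallsetminus\bigcup_{l\ne i}D_l$. We first show that $g\bmod\varpi^n$ extends to $X'_n$. Let $j:X_n^{\ord}\to X'_n$ be the inclusion, and let $P_n$ be the $\psi$-eigenspace of the module of polar parts
$$H^0\bigl(X'_n,\ j_*j^*\omega^k/\omega^k\bigr).$$
Since $T_i$ is a map of sheaves on all of $X$ and the correspondence preserves each $D_l$, it acts on $P_n$. The polar part of $g$ is killed by $T_i-\lambda_i$. In view of the exact sequences $0\to P_1\to P_n\to P_{n-1}$, it suffices to show that $T_i-\lambda_i$ is injective on $P_1$.

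Suppose that it kills a non-zero element. We work over the semi-local ring of $X_1$ at the generic points of $D_i$. Let $x$ be an equation of $D_i$ there, and represent the element by a rational section $s$ of $\omega^k$. Let $m\ge1$ be its largest pole order along a component of $D_i$. On rational sections, write $T_i=U+V$, where $U$ and $V$ are the contributions of $Y^e$ and $Y^m$.

If $k_i=2$, then $V=0$. If $k_i=1$, then $V=(\phi^*/p)\circ p_2^*$, and $\phi^*/p$ has a pole of order exactly one along $Z$. Indeed, write $\phi'\phi=\pi_i$. On $Y^m$, the isogeny $\phi'$ induces the Verschiebung of $A[\fp_i^\infty]$, so $\phi^*/p$ is a unit times the inverse of the Hasse invariant on $\omega_i$. On the other $\omega_l$, the map $\phi^*$ is an isomorphism.

Next, $p_1^*(x)^{\lceil m/p\rceil}p_2^*s$ is regular on $Y^e$. Extend it to a regular section $s'$ on $Y^e\cup Y^m$, which is possible as our base is affine. Then $x^{\lceil m/p\rceil}Us$ is the difference between the regular section $T_i(s')$ and the contribution of $s'|_{Y^m}$. So the pole orders of $Us$ are at most $\lceil m/p\rceil+1$ if $k_i=1$, and at most $\lceil m/p\rceil$ if $k_i=2$.

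\smallskip
Assume $k_i=1$. Then $Vs$ has a pole of order $pm+1$ along some component of $D_i$. This exceeds both $m$ and $\lceil m/p\rceil+1$, so $(T_i-\lambda_i)s$ is not regular, a contradiction.

\smallskip
Assume $k_i=2$. As $\lambda_i$ is a unit, we get $m\le\lceil m/p\rceil$, that is, $m=1$. The Kodaira--Spencer isomorphism gives
$$\omega^k\cong\Omega_X^d\otimes\cL,\qquad\cL=\bigotimes_{l\ne i}\omega_l^{k_l-2}.$$
Under it, $\phi^*$ on $\omega^{(2,\dots,2)}$ becomes $N_{F/\QQ}(\pi_i)=p$ times the pull-back of $d$-forms, while $\phi^*$ is an isomorphism on $\cL$. Therefore $U$ is the pull-back by $p_2$, followed by $\phi^*$ on $\cL$ and by the trace of $d$-forms along $p_1|_{Y^e}$. In the coordinates of \S\ref{ssec:hmv}, this trace is the Cartier operator in $x_i$, which preserves the residue at a simple pole.

Thus $T_i$ acts on the residue of $s$, a non-zero section of $\cL$ on $D_i\cap X_1'$, by pull-back along the isogeny $A\to A/H$, where $H$ is the kernel of Frobenius in $A[\fp_i]$. The composite of two successive such isogenies is $\pi_i:A\to A$, which multiplies the level structure by $\pi_i$. Hence $T_i^2$ multiplies the residue by $\psi(\pi_i)\pi_i^{k-2}=c(\pi_i)/p$. This contradicts the assumption on $\lambda_i^2$.

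\smallskip
Letting $i$ vary, we see that $g\bmod\varpi^n$ extends to the complement of a closed subset of codimension two in $X_n$. As $X_n$ is Cohen--Macaulay, it extends to $X_n$. By the Koecher principle \cite[Proposition 4.9]{Rap}, it extends to a toroidal compactification. The theorem on formal functions then shows that $g\in H^0(X,\omega^k)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:crit}}

Fix a refinement and put $\gamma(\nu)=\prod_i\chi_{2,i}(\tau_i(\nu))$. For totally positive $\nu$, the reciprocity law gives $\prod_{v\nmid\infty}\delta_v(\nu)=1$. Combining it with (b), we find
\begin{equation}\label{eq:rec}
\delta(\Frob_v)\gamma(\pi)^2=c(\pi)\quad\text{for }v=(\pi)\nmid Np,\qquad
p^{k_i-1}\eta_i(p)\gamma(\pi_i)^2=c(\pi_i).
\end{equation}
Set $\alpha_i=\gamma(\pi_i)\in\cO^\times$ and $\beta_i=p^{k_i-1}\eta_i(p)\alpha_i$, so that $\alpha_i\beta_i=c(\pi_i)$. Let $f^0$ be the part of $f(\rho)$ with indices prime to $p$. As formal series,
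$$f(\rho)=\prod_i(1-\alpha_iW_i)^{-1}f^0.$$
If $k_i=1$, changing the refinement at $i$ exchanges $\alpha_i$ and $\beta_i$. It affects neither $f^0$ nor the other $\alpha_l$, because $\eta_i$ is unramified. Now consider
$$g=\prod_i(1-\alpha_iW_i)^{-1}(1-\beta_iW_i)^{-1}f^0=\sum a(g,\nu)q^\nu.$$
If $k_i=1$, then $\alpha_i-\beta_i$ is a unit, and the $i$-th factor equals
$$\frac{\alpha_i(1-\alpha_iW_i)^{-1}-\beta_i(1-\beta_iW_i)^{-1}}{\alpha_i-\beta_i}.$$
If $k_i=2$, then $p\mid\beta_i$, so $(1-\beta_iW_i)^{-1}$ converges as an operator on $\cV_k(\psi)$. Lemma \ref{lem:padic}, applied to all refinements, therefore gives $g\in\cV_k(\psi)$.

By \eqref{eq:hecke}, $T_ig=(\alpha_i+\beta_i)g$. For $k_i=2$, this eigenvalue is a unit, and
$$(\alpha_i+\beta_i)^2\equiv\alpha_i^2\not\equiv\eta_i(p)\alpha_i^2=c(\pi_i)/p\pmod\varpi.$$
So $g$ is classical by Lemma \ref{lem:class}. It is cuspidal because its weight is not parallel, and $a(g,1)=1$. By \eqref{eq:coef} and \eqref{eq:rec}, it is an eigenform of $T(\pi)$ for every $v=(\pi)\nmid Np$, and the roots of $z^2-a(g,\pi)z+c(\pi)$ are the eigenvalues of $\gamma(\pi)\rho(\Frob_v)$.

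It remains to pass from $\SL_2$ to $\GL_2$. Since $-1\in\Gamma_0(N)$ and $g\ne0$, the rule $u^2\mapsto\psi(u)^{-1}\sgn(u)^k$ defines a character of finite order of $(O_F^\times)^2$. By Chevalley's theorem that subgroups of finite index in $O_F^\times$ are congruence subgroups \cite{Che}, it is the restriction of a character $\vartheta$ of some $(O_F/\mathfrak m)^\times$. The twist $\sum\vartheta(\nu)a(g,\nu)q^\nu$ is a non-zero cusp form whose character $\psi'=\psi\vartheta^2$ satisfies $\psi'(u)=\sgn(u)^k$ for all units $u$.

Totally positive units are squares, so this twist is modular for the corresponding congruence subgroup of $\GL_2^+(F)$. As $F$ has narrow class number one, it defines an adelic cusp form with central character of finite order. It is an eigenform at almost all primes, and its Satake parameters are proportional to the eigenvalues of the $\rho(\Frob_v)$. The newform it generates has the required properties.\qed

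\section{Infinite families of non-CM newforms of partial weight one}\label{sec:families}

We keep the notation of \S\ref{ssec:shim} and assume the following:

\smallskip
\noindent(T) \emph{The curve $S$ has genus zero and exactly three elliptic points, whose orders are pairwise distinct and prime to $p$.}
\smallskip

The three points are then $F$-rational, so $S\cong\PP^1_F$, and their inertia groups inject into $\PGL_2(\FF_p)$.

Let $\cN\subset\PGL_2(\FF_p)$ be the normaliser of the diagonal torus, and put $S_\cN=S_1/\cN$. The covering $S_\cN\to S$ corresponds to the action of $\PGL_2(\FF_p)$ on the two-element subsets of $\PP^1(\FF_p)$. It is geometrically connected, since $\PSL_2(\FF_p)$ is doubly transitive.

\begin{thm}\label{thm:main}
Assume {\rm(T)} and the following two conditions:

{\rm(1)} some elliptic point $P$ has order $e\ge3$ dividing $p-1$,

{\rm(2)} the curve $S_\cN$ has genus zero.

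\noindent Then $S_\cN\cong\PP^1_F$, and there is a non-empty open set $\Omega\subset\prod_{v\mid p}S_\cN(F_v)$ such that, for all $t\in S_\cN(F)\cap\Omega$ outside a thin set, $r_t$ has open image and is modular of weight $(2,1,\dots,1)$. The corresponding newforms are non-CM and lie in infinitely many twist classes.
\end{thm}

We need two lemmas. The first concerns the places away from $p$; its part (2) is a well-known argument on coverings with three branch points (compare \cite[\S8.4]{Ser92}).

\begin{lem}\label{lem:away}
Let $x\in S^\circ(F)$.

\noindent{\rm(1)} The representation $r_x$ is finitely ramified.

\noindent{\rm(2)} We have $r_x(c)\ne1$ for every complex conjugation $c\in G_F$.
\end{lem}

\begin{proof}
(1) Choose a number field $L$ and an $L$-point $x'$ above $x$ on a geometrically connected component $S'$ of $S_1\otimes L$. The coverings $S_n\to S_1$ are \'etale, so $r$ induces a map from $\pi_1(S',x')$ to a pro-$p$ group, with open geometric image. Let $w\nmid p$ be a prime of good reduction for $S'$. By Grothendieck's specialisation theorem, the inertia group $I_w$ acts trivially on the maximal pro-$p$ quotient of the geometric fundamental group based at $x'$. Hence $r_x(I_w)$ centralises an open subgroup of $\PGL_2(\ZZ_p)$, and so is trivial.

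(2) At the given real place, $x$ lies on an arc of $\PP^1(\RR)$ joining two elliptic points. One of them has order greater than $2$. Let $\ell$ be the loop which runs from $x$ along the arc, circles this point and returns. Complex conjugation sends $\ell$ to $\ell^{-1}$. Thus $r_x(c)$ conjugates $r(\ell)$ to $r(\ell)^{-1}\ne r(\ell)$.
\end{proof}

\begin{lem}\label{lem:local}
Assume condition {\rm(1)} of Theorem \ref{thm:main}. For each $v\mid p$, there is a non-empty open set $\Omega_v\subset S_\cN(F_v)$ lying over $S^\circ$ such that, for $t\in\Omega_v$,
$$r_t\cong\begin{pmatrix}\epsilon\eta&*\\0&1\end{pmatrix}\ \text{ if }v=\fp,\qquad
r_t\cong\begin{pmatrix}\eta&0\\0&1\end{pmatrix}\ \text{ if }v\ne\fp,$$
where $\eta$ is an unramified character of $G_{F_v}$ with non-trivial reduction.
\end{lem}

\begin{proof}
Take $C=C_H$ as in Theorem \ref{thm:car}, with $H$ normal in the prime-to-$v$ part $K^v$ of $K$ and so small that $C$ has no elliptic points. Then $C\to S$ is a Galois covering, \'etale over $S^\circ$. Its group $\Gamma$ is a finite quotient of $K^v$, because $K_v=F_v^\times\GL_2(O_{F_v})$ and $F^\times$ acts trivially. So $\Gamma$ acts on the smooth model of $C$.

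A point of $C$ above $P$ is an isolated fixed point of an element of order $e$. Since $p\nmid e$, the fixed scheme of this element is smooth over $O_{F_v}$, and the component through our point is finite \'etale. Therefore all points of $C$ above $P$ are defined over $F_v^{\nr}$.

\smallskip
We next describe the specialisations near $P$. Let
$$\varphi:\pi_1(S^\circ_{F_v})\longrightarrow\Gamma\times\PGL_2(\FF_p)$$
classify the coverings $C$ and $S_1$, and let $u$ be a coordinate on $S$ vanishing at $P$. As $\mu_e\subset F_v=\QQ_p$, the restriction of $\varphi$ to the absolute Galois group of $F_v((u))$ factors through $G_{F_v}\times\mu_e$. Write it as a product $\varphi_0\cdot h$ of commuting homomorphisms. Both components of $h$ are injective. For $x\in S^\circ(F_v)$ close to $P$, the specialisation $\varphi_x$ is conjugate to
\begin{equation}\label{eq:near}
\sigma\longmapsto\varphi_0(\sigma)\,h\bigl(\sigma(u(x)^{1/e})/u(x)^{1/e}\bigr).
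\end{equation}
Indeed, for each of the finitely many classes $b\in F_v^\times/(F_v^\times)^e$, the normalised pull-back along $u=bw^e$ is \'etale at $w=0$. Its fibre there is given by \eqref{eq:near} with $b$ in place of $u(x)$, and the fibres of an \'etale covering are locally constant by Krasner's lemma.

Since the points of $C$ above $P$ are defined over $F_v^{\nr}$, the $\Gamma$-component of $\varphi_0$ maps the inertia group $I_v$ into that of $h(\mu_e)$. Every homomorphism $I_v\to\mu_e$ is a power of the Kummer character of $p$. Hence the $\Gamma$-component of $\varphi_x$ is unramified when the valuation of $u(x)$ lies in a suitable class modulo $e$. Such an $x$ satisfies:

\smallskip
(i) \emph{$x$ lifts to $C(F_v^{\nr})$.}
\smallskip

The other component $\bar r_x$ centralises an element of order $e$. As $e\ge3$ divides $p-1$, this centraliser is a split torus. So $\bar r_x\cong\mathrm{diag}(\xi_x,1)$ for a character $\xi_x:G_{F_v}\to\FF_p^\times$. Multiplying $u(x)$ by units multiplies $\xi_x$ by each of the $e$ unramified characters of order dividing $e$. The characters $1,\overline\epsilon,\overline\epsilon^{-1}$ have distinct restrictions to $I_v$, so at most one of these $e$ choices is among them. We can thus also arrange:

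\smallskip
(ii) \emph{$\bar r_x\cong\mathrm{diag}(\xi_x,1)$ with $\xi_x\notin\{1,\overline\epsilon,\overline\epsilon^{-1}\}$.}
\smallskip

Both conditions are open in $x$, and (ii) implies that $x$ lifts to $S_\cN(F_v)$. Let $\Omega_v$ be the set of points of $S_\cN(F_v)$ whose image $x$ lies in $S^\circ$ and satisfies (i) and (ii).

By (i), properness and Theorem \ref{thm:car}(1), such an $x$ lifts to a point of the limit of the integral models with values in the ring of integers of $F_v^{\nr}$. If $v\ne\fp$, this limit dominates every $S_n$, so $r_x$ is unramified. By (ii), the eigenvalues of Frobenius are distinct modulo $p$, which gives the assertion.

If $v=\fp$, Theorem \ref{thm:car}(2) shows that $r_x|_{I_v}$ is the projectivised Tate module of a $p$-divisible group of height $2$ and dimension $1$ over $\ZZ_p^{\nr}$. If this group were supersingular, inertia would act on its $p$-torsion through the fundamental characters of level two \cite[\S1.9]{Ser72}. Then $\bar r_x(I_v)$ would have order $p+1$, contrary to (ii). So the group is ordinary, and $r_x|_{I_v}\cong\left(\begin{smallmatrix}\epsilon&*\\0&1\end{smallmatrix}\right)$.

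There is only one $I_v$-stable line for which the ratio of the diagonal characters is $\epsilon$, and it is therefore stable under $G_{F_v}$. The ratio on $G_{F_v}$ is $\epsilon\eta$ with $\eta$ unramified. Finally, $\overline\epsilon\,\overline\eta=\xi_x^{\pm1}\ne\overline\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An element of order $e$ fixes exactly one two-element subset of $\PP^1(\FF_p)$. So $S_\cN$ has a unique unramified point above $P$. This point is $F$-rational, whence $S_\cN\cong\PP^1_F$. Put $\Omega=\prod_{v\mid p}\Omega_v$.

Let $G_0$ be the inverse image of $\cN\cap\PSL_2(\FF_p)$ in $\PSL_2(\ZZ/p^2)$. It is contained in the geometric monodromy group of $r\bmod p^2$ over $S_\cN$. For a finite extension $L/F$, let $\mathcal H_L$ be the set of $t\in S_\cN(F)$ above $S^\circ$ such that $r_t(G_L)\bmod p^2$ contains $G_0$. The complement of $\mathcal H_L$ is thin. By Hilbert's irreducibility theorem with weak approximation \cite[\S\S3.2--3.5]{Ser92}, the set $\mathcal H_L\cap\Omega$ is non-empty.

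\smallskip
Let $t\in\mathcal H_{F(\zeta_p)}\cap\Omega$. The kernel of $\PGL_2(\ZZ_p)\to\PGL_2(\FF_p)$ is a pro-$p$ group whose Frattini quotient is its image modulo $p^2$. This image lies in $G_0$, so $r_t(G_F)$ contains the whole kernel and is open.

By Tate's theorem, $\bar r_t$ lifts to a representation $\rhobar:G_F\to\GL_2(\cO/\varpi)$ for some $\cO$. Squaring is bijective on $1+\varpi\cO$. Hence there is a unique $\rho:G_F\to\GL_2(\cO)$ which lifts both $r_t$ and $\rhobar$ and whose determinant is the Teichm\"uller lift of $\det\rhobar$. By Lemma \ref{lem:away}, it is finitely ramified and totally odd. By Lemma \ref{lem:local}, it satisfies conditions (b) and (c) of Proposition \ref{prop:crit} with $k=(2,1,\dots,1)$.

We check (a). The group $\bar r_t(G_{F(\zeta_p)})$ lies in $\cN$, which has order prime to $p$. It contains $\cN\cap\PSL_2(\FF_p)$, a dihedral group of order $p-1\ge6$, and so is non-abelian. Thus $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and $\rhobar$ is induced from a character of a quadratic extension of $F$. The Teichm\"uller lift of this character induces a totally odd Artin representation, which comes from a theta series of parallel weight one. Multiplying by a lift of a power of the total Hasse invariant and applying the Deligne--Serre lemma shows that $\rhobar$ is modular.

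By Proposition \ref{prop:crit}, $r_t$ is modular of weight $(2,1,\dots,1)$. Let $\Pi_t$ be a corresponding newform.

\smallskip
If $\Pi_t\cong\Pi_t\otimes\chi$ with $\chi\ne1$, then $\chi$ is quadratic, and $r_t(\Frob_v)$ has trace zero for a set of primes of density at least $1/2$. This contradicts Chebotarev's theorem, as the elements of trace zero form a closed set of measure zero in the open group $r_t(G_F)$. So $\Pi_t$ is non-CM.

If $\Pi_t$ and $\Pi_{t'}$ are twist-equivalent, then the adjoint representations of $\bar r_t$ and $\bar r_{t'}$ have the same characteristic polynomials. They are semisimple, hence isomorphic by the Brauer--Nesbitt theorem, so $\ker\bar r_t=\ker\bar r_{t'}$. Given $t_1,\dots,t_n$, let $L$ contain $\zeta_p$ and the fields cut out by the $\bar r_{t_j}$. Any $t\in\mathcal H_L\cap\Omega$ has $\bar r_t(G_L)\ne1$, and therefore yields a new twist class.
\end{proof}

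We now verify the hypotheses in the three cases of Theorem B.

\begin{cor}\label{cor:three}
The conclusion of Theorem \ref{thm:main} holds for
$$(F,p)=(\QQ(\sqrt2),7),\qquad(\QQ(\sqrt5),11),\qquad(\QQ(\zeta_7)^+,13).$$
\end{cor}

\begin{proof}
Each $F$ has narrow class number one, and $p$ is totally split in it. In the quadratic cases, let $B$ be ramified exactly at one real place and at the prime above $2$. In the cubic case, let it be ramified exactly at two real places. By Takeuchi's classification \cite{Tak}, $S$ is the quotient of the upper half-plane by the triangle group $(2,3,8)$, $(2,4,5)$ or $(2,3,7)$ respectively. So (T) holds, and condition (1) holds with $e=3$, $5$, $3$.

The covering $S_\cN\to S$ has degree $n=p(p+1)/2$. An involution in $\PGL_2(\FF_p)$ fixes exactly $(p+1)/2$ two-element subsets of $\PP^1(\FF_p)$. An element of order greater than $2$ and prime to $p$ fixes one such subset if its order divides $p-1$, and none otherwise. Applying this to the inertia generators and their powers gives the following cycle types.
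$$
\begin{array}{c|c|c|lll|c}
p&\text{orders}&n&\multicolumn{3}{c|}{\text{cycle types}}&\text{number of cycles}\\\hline
7&(2,3,8)&28&1^4\,2^{12},&1^1\,3^9,&4^1\,8^3&16+10+4=30\\
11&(2,4,5)&66&1^6\,2^{30},&2^3\,4^{15},&1^1\,5^{13}&36+18+14=68\\
13&(2,3,7)&91&1^7\,2^{42},&1^1\,3^{30},&7^{13}&49+31+13=93
\end{array}
$$
There are $n+2$ cycles in each case. By the Riemann--Hurwitz formula, $S_\cN$ has Euler characteristic $2n-(3n-(n+2))=2$. This is condition (2).
\end{proof}

\begin{cor}\label{cor:bc}
Let $F$ be one of these three fields, and let $F'/F$ be a totally real finite solvable Galois extension. There are infinitely many twist classes of non-CM newforms over $F'$ of weight $2$ at the real places above $\tau_1$ and weight $1$ at the others.
\end{cor}

\begin{proof}
Apply Langlands' cyclic base change repeatedly to the $\Pi_t$. The image of $r_t$ stays open over every number field, so the argument with traces given above excludes self-twists at each step. The base changes are thus cuspidal and non-CM. Taking $L\supset F'$ in the last paragraph of the proof of Theorem \ref{thm:main} shows that they lie in infinitely many twist classes.
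\end{proof}

This completes the proof of Theorem B. We end with two limitations of the construction. First, it needs a covering of small genus at a totally split prime, so it says nothing about an arbitrary totally real field. Second, all weights obtained have mixed parity. We do not know whether a fixed totally real field can carry infinitely many twist classes of non-CM newforms of partial weight one whose weights are all odd, as in the example of \cite{MS}.

\end{document}
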